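\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Zeros of Characteristic Polynomials]{On the Zeros of Characteristic Polynomials: Bond Lattices and Linial-Dowling Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lazar and Wachs computed the characteristic polynomials of Hetyei's homogenized Linial arrangement and of its Dowling analogs. We determine which numbers are zeros of characteristic polynomials of subarrangements of these Dowling analogs. The answer is the same for bond lattices and for arbitrary geometric lattices: they are the algebraic integers with no conjugate in $(-\infty,1)\cup(1,32/27]$. This characterizes the zeros of chromatic polynomials and proves the $\alpha+n$ and $n\alpha$ conjectures recorded by Cameron and Morgan. We also show that every monic integer polynomial with no zero in $(-\infty,1)\cup(1,3/2]$ is, up to linear factors, the characteristic polynomial of a bond lattice. Hence every finite Galois extension of $\Q$ is the splitting field of a chromatic polynomial.
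\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a finite ranked poset of length $r$ with minimum $\hat 0$ and M\"obius function $\mu_P$. Its {\em characteristic polynomial} is
$$\chi_P(t):=\sum_{x\in P}\mu_P(\hat 0,x)\,t^{r-\rk(x)}.$$
When $P$ is the intersection poset $\mathcal L(\mathcal A)$ of a real hyperplane arrangement, $|\chi_P(-1)|$ counts the regions of $\mathcal A$, by Zaslavsky's theorem \cite{Zas}. For the best known arrangements the zeros of $\chi_P$ are very regular. For the braid arrangement $\{x_i-x_j=0: 1\le i<j\le n\}$ they are $1,2,\dots,n-1$. For the Linial arrangement $\{x_i-x_j=1:1\le i<j\le n\}$, Postnikov and Stanley \cite{PS} prove that they all have real part $n/2$.

Both arrangements are slices of the {\em homogenized Linial arrangement} of Hetyei \cite{Het},
$$\mathcal H_{2n-3}:=\{x_i-x_j=y_i : 1\le i<j\le n\}.$$
Lazar and Wachs \cite{LW1,LW2} identify its intersection lattice with the bond lattice of a bipartite graph. They obtain a generating function for its characteristic polynomials, which specialize, up to sign, to the median Genocchi numbers at $t=-1$ and to the Genocchi numbers at $t=0$. These polynomials need not split over $\Z$. For instance,
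$$\chi_{\mathcal L(\mathcal H_5)}(t)=(t-1)^3(t^2-3t+3).$$
With $\omega=e^{2\pi i/m}$, Lazar and Wachs \cite{LW1} also treat the {\em homogenized Linial-Dowling arrangement} in $\C^{2n}$,
$$\mathcal H^m_{2n-1}:=\{x_i-\omega^{l}x_j=y_i : 1\le i<j\le n,\ 0\le l<m\}\cup\{x_i=y_i:1\le i\le n\}.$$

These examples raise a general question. Which numbers can be zeros, and which polynomials can be factors, of the characteristic polynomial of an arrangement? For bond lattices this is part of the problem of Read \cite{Read} and Wilf \cite{Wilf} of deciding which polynomials are chromatic.

Two restrictions are known. A zero must be an algebraic integer, and none of its conjugates can lie in
\begin{equation}\label{Jeq}
J:=(-\infty,1)\cup(1,32/27].
\end{equation}
The second restriction is due to Jackson \cite{Jac} for graphs and to Edwards, Hierons and Jackson \cite{EHJ} for all geometric lattices. In the other direction, Thomassen \cite{Tho} shows that the real zeros of chromatic polynomials are dense in $[32/27,\infty)$, and Sokal \cite{Sok} shows that the complex zeros are dense in $\C$.

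Density does not decide whether a given number is a {\em chromatic root}, that is, a zero of a chromatic polynomial. Cameron and Morgan \cite{CM} study this problem and record two conjectures from 2008. The {\em $\alpha+n$ conjecture} says that for every algebraic integer $\alpha$ there is a natural number $n$ such that $\alpha+n$ is a chromatic root. The {\em $n\alpha$ conjecture} says that positive integer multiples of chromatic roots are chromatic roots. The first is proved for quadratic integers in \cite{CM} and for cubic integers by Bohn \cite{Bohn1}, who also proves the second for a dense set of chromatic roots \cite{Bohn2}. Even single numbers have needed separate work: Harvey and Royle \cite{HR} show that $(5+\sqrt5)/2$ is a chromatic root.

Here we prove that the two known restrictions are the only ones (Theorem~\ref{mainth}). Every algebraic integer with no conjugate in $J$ is a zero of the characteristic polynomial of a bond lattice, and also of a subarrangement of some $\mathcal H^m_{2n-1}$. In particular,
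\begin{equation}\label{rootseq}
\{\text{chromatic roots}\}=\{0\}\cup\{\text{algebraic integers with no conjugate in } J\}.
\end{equation}
Both conjectures follow at once.

We use the familiar method of replacing an edge by a two-terminal graph, or gadget, which acts as an edge with a modified weight; see \cite{Sok,JS,GJ}. Series and parallel compositions of gadgets are the tools behind the density theorems. A key step in our proof is to attach gadgets to distinct vertices of a clique, which makes their weights {\em add}.\footnote{Large cliques also supply the free parameters in the constructions of \cite{CM,Bohn1,Bohn2}.} Producing the zero $\alpha$ then becomes a linear problem in nonnegative integers, which we solve by a convexity argument in $\Q(\alpha)\otimes\R$.

The same construction also controls the other zeros of the polynomial. We show that if $f\in\Z[t]$ is monic and has no zero in $(-\infty,1)\cup(1,3/2]$, then some bond lattice has characteristic polynomial
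$$f(t)\prod_{k\ge1}(t-k)^{m_k},\qquad m_k\ge 0$$
(Theorem~\ref{splitth}). This solves the problem of Read and Wilf up to linear factors, except for polynomials with a zero in $(32/27,3/2]$. For those we obtain only divisibility.

\section{Preliminaries}

\noindent{\bf Hyperplane Arrangements.}
We refer to \cite{Sta} for the facts in this paragraph and the next. Let $\mathcal A$ be an arrangement in $\C^d$ whose intersection poset has length $r$. Whitney's formula states that
\begin{equation}\label{whiteq}
t^{d-r}\chi_{\mathcal L(\mathcal A)}(t)=\sum_{S}(-1)^{|S|}\,t^{\dim\bigcap S},
\end{equation}
where $S$ ranges over the subsets of $\mathcal A$ with nonempty intersection. If all the hyperplanes pass through the origin, then $\mathcal L(\mathcal A)$ is a geometric lattice. The {\em cone} over $\mathcal A$ is obtained by homogenizing the equations with a new variable $z$ and adding the hyperplane $z=0$. Coning multiplies the characteristic polynomial by $t-1$.

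\medskip\noindent{\bf The Bond Lattice of a Graph.}
Graphs are finite and simple. The {\em bond lattice} $\Pi_G$ is the geometric lattice of partitions of the vertex set of $G$ into blocks that induce connected subgraphs. If $G$ has $c$ components, its chromatic polynomial is
$$\ch_G(t)=t^c\chi_{\Pi_G}(t).$$
We write $(t)_k=t(t-1)\cdots(t-k+1)$. If $G$ contains a clique of size $k$, then $\ch_G(t)/(t)_k$ is a monic integer polynomial. It counts the extensions to $G$ of a fixed proper coloring of the clique.

\medskip\noindent{\bf Zero-Free Intervals.}
The following result gives the necessity of our condition.

\begin{theorem}[\cite{EHJ}]\label{EHJth}
The characteristic polynomial of a finite geometric lattice has no zero in the set $J$ of \eqref{Jeq}.
\end{theorem}

\noindent{\bf Rotations.}
Let $\mathbb T$ be the unit circle. For each $\zeta\in\mathbb T^r$, some subsequence of $\zeta,\zeta^2,\dots$ tends to the identity. Hence a closed submonoid of $\mathbb T^r$ is a subgroup. If $\zeta\in\mathbb T$ is not real, the limit points of its sequence of powers form a closed subgroup with at least three elements, and so every open half circle contains one of them.

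\medskip\noindent{\bf Archimedean Semirings.}
In Section~\ref{splitsec} we use the representation theorem of Krivine \cite{Kri}, also called the Kadison--Dubois theorem; see \cite[Section 5.4]{Mar}.

\begin{theorem}\label{Krith}
Let $R$ be a commutative $\Q$-algebra. Let $S\subseteq R$ contain $\Q_{\ge0}$ and be closed under addition and multiplication. Suppose that for each $g\in R$ there is an integer $c$ with $c+g\in S$. If $g\in R$ satisfies $\varphi(g)>0$ for every unital ring homomorphism $\varphi:R\to\R$ that is nonnegative on $S$, then $g\in S$.
\end{theorem}

\section{The zeros of characteristic polynomials}

In this section we prove the following characterization. A number is counted among its own conjugates.

\begin{theorem}\label{mainth}
For $\alpha\in\C$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\alpha$ is an algebraic integer with no conjugate in $(-\infty,1)\cup(1,32/27]$.
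\item[(b)] $\chi_L(\alpha)=0$ for some finite geometric lattice $L$.
\item[(c)] $\chi_{\Pi_G}(\alpha)=0$ for some graph $G$.
\item[(d)] $\chi_{\mathcal L(\mathcal A)}(\alpha)=0$ for some $m,n\ge1$ and some subarrangement $\mathcal A$ of $\mathcal H^m_{2n-1}$.
\end{enumerate}
\end{theorem}

\subsection{A clique adds the weights of gadgets}

A {\em gadget of level $k$} is a graph $H$ with two distinct nonadjacent vertices $r,s$, called the {\em terminals}, and a clique $A$ of $k\ge0$ other vertices, called the {\em base}. Each vertex of $A$ must be adjacent to both terminals. The remaining vertices are {\em inner}.

Fix a proper $t$-coloring of $A\cup\{r,s\}$. Denote the number of its extensions to $H$ by $e_H(t)$ if the terminals have equal colors, and by $d_H(t)$ if they have different colors. Thus
$$e_H=\ch_{H/rs}/(t)_{k+1},\qquad d_H=\ch_{H+rs}/(t)_{k+2},$$
where $H/rs$ and $H+rs$ are obtained by identifying and by joining the terminals. These are monic integer polynomials of the same degree. Put
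$$w_H:=e_H/d_H,\qquad p_H:=1-w_H.$$
We call $w_H$ the {\em weight} of $H$. We say that $H$ is {\em regular at} $a\in\C$ if $d_H(a)\neq0$.

For $k\ge2$, let $B_k$ be the gadget of level $k-2$ with one inner vertex, adjacent to all the other vertices. Then $d_{B_k}=t-k$, and we write
\begin{equation}\label{Beq}
u_k:=w_{B_k}=\frac{t-k+1}{t-k},\qquad \lambda_k:=p_{B_k}=\frac1{k-t}.
\end{equation}

The level of a gadget can be raised, without changing $e_H$ or $d_H$, by adding base vertices that have no inner neighbors. The {\em parallel composition} of two gadgets is formed by raising them to a common level and identifying their bases and their corresponding terminals. It multiplies each of $e$, $d$ and $w$.

Our main construction is as follows. Let $H_1,\dots,H_N$ be gadgets of level at most $k$, and raise them to level $k$. Take a clique $A\cup\{s_1,\dots,s_N\}$ with $|A|=k$, and a further vertex $c$ adjacent to all of $A$. For each $i$, attach $H_i$ with base $A$ and terminals $r=c$, $s=s_i$. We call the result the {\em hub graph} $G_k(H_1,\dots,H_N)$. We also allow $H_i$ to be the edge $cs_i$, for which $e=0$, $d=1$ and $p=1$.

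\begin{lemma}\label{hublem}
Let $G=G_k(H_1,\dots,H_N)$ and $\Phi=k-t+\sum_{i}p_{H_i}$. Then
\begin{equation}\label{hubeq}
\frac{\ch_G(t)}{(t)_{k+N}}=-\Phi\prod_{i=1}^N d_{H_i}.
\end{equation}
If $N\ge2$, deleting the edge $s_1s_2$ from $G$ gives a gadget $H$ with terminals $s_1,s_2$ and base $A\cup\{s_3,\dots,s_N\}$, for which
\begin{equation}\label{sereq}
d_H=-\Phi\prod_{i=1}^N d_{H_i},\qquad p_H=\frac{p_{H_1}p_{H_2}}{\Phi}.
\end{equation}
\end{lemma}

\begin{proof}
Write $D=\prod_i d_{H_i}$ and $w_i=w_{H_i}$, and fix a proper coloring of the clique. If $c$ receives one of the $t-k-N$ unused colors, there are $D$ extensions. If it receives the color of $s_i$, there are $Dw_i$. The total is $D(t-k-N+\sum_i w_i)=-D\Phi$. This proves \eqref{hubeq} and the formula for $d_H$.

When $s_1$ and $s_2$ have the same color, the same count gives
$$e_H=D\Big(t-k-N+1+w_1w_2+\sum_{i\ge3}w_i\Big).$$
Hence $e_H-d_H=D(1-w_1)(1-w_2)$, and the formula for $p_H$ follows.
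\end{proof}

For $N=2$ we call $H$ the {\em series composition of $H_1$ and $H_2$ at level $k$}.

\begin{example}\label{iex}
A path with four edges is a gadget of level $0$ with $d=((t-1)^4-1)/t$ and $e=d+1$. The hub graph of five such paths, with $k=0$, has $21$ vertices. Its chromatic polynomial is
$$(t)_5\,d^4\,\big((t-1)^4+4\big)=(t)_5\,d^4\,(t^2+1)(t^2-4t+5).$$
So $\sqrt{-1}$ is a chromatic root.
\end{example}

To reach the Linial-Dowling arrangements we keep track of parity. A gadget is {\em even} if deleting the edges inside $A$ leaves a bipartite graph with $A$ on one side and $r,s$ on the other. It is {\em odd} if deleting the edges inside $A\cup\{s\}$ leaves a bipartite graph with $A\cup\{s\}$ on one side and $r$ on the other. The following facts are immediate.
\begin{itemize}
\item $B_2$ is even.
\item Each class is closed under raising the level and under parallel composition.
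\item A series composition of two even gadgets is even.
\item A series composition of an even gadget and an edge is odd.
\end{itemize}
A hub graph of odd gadgets satisfies the hypothesis of the next lemma, with $K=A\cup\{s_1,\dots,s_N\}$. The change of variables in its proof is the one used for $\mathcal H_{2n-1}$ in \cite{LW2}.

\begin{lemma}\label{dowlem}
Let $G$ be obtained from a bipartite graph with sides $U$ and $X$ by making a set $K\subseteq U$ of size $m\ge1$ into a clique. Then for some $n\ge1$ and $c\ge0$, there is a subarrangement $\mathcal A$ of $\mathcal H^m_{2n-1}$ with
$$t^c\chi_{\mathcal L(\mathcal A)}(t)=(t-1)\ch_G(t)/(t)_m.$$
\end{lemma}

\begin{proof}
Write $K=\{v_0,\dots,v_{m-1}\}$. Label $U\setminus K$ by $2,\dots,q$ and $X$ by $q+1,\dots,n$. Put $z_i=x_i-y_i$ for $i\le q$ and $z_j=x_j$ for $j>q$. These linear forms are independent. Let $\mathcal A$ consist of $z_1=0$, the hyperplane $z_1=\omega^lz_j$ for each edge $v_lj$ with $j\in X$, and the hyperplane $z_i=z_j$ for each edge $ij$ with $i\in U\setminus K$. All of these belong to $\mathcal H^m_{2n-1}$.

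In the variables $z_1,\dots,z_n$, this is the cone over the affine arrangement obtained by setting $z_1=1$. The hyperplanes of that arrangement correspond to the edges of the bipartite graph. A set $S$ of them has nonempty intersection exactly when no component of the spanning subgraph with edge set $S$ contains two vertices of $K$. The dimension of the intersection is then the number of components that miss $K$. So the sum in \eqref{whiteq} is the inclusion-exclusion formula for the number of extensions of a proper coloring of $K$, which is $\ch_G(t)/(t)_m$.
\end{proof}

\subsection{Gadgets of large weight}

Call $a\in\C$ {\em admissible} if it is nonreal, or if it is real, irrational and greater than $32/27$. The next lemma adapts known constructions. The long paths in its first case come from \cite{Sok}. The iteration in its last case is the source of the constant $32/27$ in \cite{Jac,Tho,JS,GJ}.

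\begin{lemma}\label{evenlem}
If $a$ is admissible, there is an even gadget $H$, regular at $a$, with $|w_H(a)|>1$.
\end{lemma}

\begin{proof}
{\em Case 1: $a$ is not real.} Put $\nu(t)=(t-2)(t-k)+1$, with $k$ so large that $\nu(a)$ is nonreal and $|\nu(a)|>1$. Let $H$ be the series composition of $j$ copies of $B_2$ at level $k$. Once the base is colored, the terminals and junction vertices have $t-k$ available colors. Each copy of $B_2$ has transfer matrix $I+(t-2)E$, where $E$ is the all-ones matrix of order $t-k$. The $j$th power of this matrix is $I+\frac{\nu^j-1}{t-k}E$. Hence
$$d_H(a)=\frac{\nu(a)^j-1}{a-k}\ne0,\qquad w_H(a)-1=\frac{a-k}{\nu(a)^j-1}=(a-k)\,\nu(a)^{-j}(1+o(1)).$$
Since $\nu(a)$ is not real, the last quantity has positive real part for some $j$.

{\em Case 2: $a>3/2$.} The gadget $B_2$ has weight $(a-1)/(a-2)$, which suffices.

{\em Case 3: $32/27<a<3/2$.} Let $V$ be the set of values $w_H(a)$, where $H$ is even, of level $0$, and regular at $a$. This set is closed under multiplication. Suppose that $V\subseteq[-1,1]$. Put $\rho=(2-a)/2$, so that $1/4<\rho<11/27$. By \eqref{sereq}, if $v,v'\in V$ and $v+v'\ne2\rho$, then $V$ contains
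$$\Sigma(v,v'):=1+\frac{(1-v)(1-v')}{v+v'-2\rho}.$$
We have $\Sigma(v,v)>1$ for $\rho<v<1$. Also $\Sigma(\rho,\rho^2)=1+\rho-1/\rho<-1$, because $11/27<\sqrt2-1$. Therefore
\begin{equation}\label{gapeq}
V\cap[\rho,1)=\emptyset.
\end{equation}
On $[0,\rho)$ the function
$$\psi(v):=-\Sigma(v,v)=\frac{v^2+a-1}{2-a-2v}$$
is positive and strictly increasing.

Suppose that $0<z<1$ and $-z\in V$. Then $z^2\in V$, so $z^2<\rho$ by \eqref{gapeq}, and $-\psi(z^2)\in V$. The maximum of $(1+z)^2(1-z)$ on $[0,1]$ is $32/27$, and $0<2-a-2z^2<1$. Hence
$$\psi(z^2)-z=\frac{(1+z)\big(a-(1+z)^2(1-z)\big)}{2-a-2z^2}\ \ge\ a-\frac{32}{27}.$$
Start from $z=-u_2(a)=(a-1)/(2-a)\in(0,1)$ and iterate $z\mapsto\psi(z^2)$. After finitely many steps we reach $z\in(0,1)$ with $-z\in V$ and $\psi(z^2)\ge1$. Since $V\subseteq[-1,1]$, we have $\psi(z^2)=1$, so $-1\in V$. Then $z\in V$, and $z<\rho$ by \eqref{gapeq}. But now $-\psi(z)\in V$ and $\psi(z)>\psi(z^2)=1$, a contradiction.
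\end{proof}

\begin{lemma}\label{oddlem}
If $a$ is admissible, there are odd gadgets $H'$ and $H''$, regular at $a$, with $|w_{H'}(a)|>1$ and $w_{H''}(a)\notin[0,\infty)$.
\end{lemma}

\begin{proof}
Take a parallel power of the gadget of Lemma~\ref{evenlem} whose weight $v$ at $a$ satisfies $\re v>1$. Compose it in series with an edge, at any sufficiently large level $k$. By \eqref{sereq}, the result is an odd gadget whose weight at $a$ is
$$\frac1{1-\xi},\qquad\text{where }\ \xi=\frac{v-1}{k+1-a}.$$
It is regular at $a$ if $\xi\ne1$. For large $k$ we have $0<|1-\xi|<1$, which gives $H'$.

If $a$ is not real, then $\xi$ is real for at most one $k$, which gives $H''$. If $a$ is real, fix a level $k>a$ and replace $v$ by a large power of itself. Then $\xi>1$, so the weight is negative.
\end{proof}

\subsection{Exact cancellation}

Let $\alpha\notin\Z$ be an algebraic integer with no conjugate in $J$. All its conjugates are admissible. Let $F=\Q(\alpha)$, and let $Y\subseteq F$ be the set of nonzero values $w_H(\alpha)$, where $H$ is an odd gadget regular at $\alpha$. This is a multiplicative monoid. A gadget is regular at $\alpha$ if and only if it is regular at any one conjugate of $\alpha$. So by Lemma~\ref{oddlem}, for each embedding $\sigma:F\to\C$ there are $y',y''\in Y$ with
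\begin{equation}\label{placeeq}
|\sigma(y')|>1,\qquad \sigma(y'')\notin[0,\infty).
\end{equation}

\begin{lemma}\label{latlem}
The additive group generated by $\{1-y:y\in Y\}$ contains $1$ and $\alpha$.
\end{lemma}

\begin{proof}
Let $H$ be the series composition of $B_2$ and an edge at level $k$. By \eqref{sereq},
$$d_H(\alpha)=\beta_k:=(\alpha-2)(\alpha-k-1)+1,\qquad p_H=1/d_H.$$
Take $k$ so large that $\beta_k,\beta_{k+1}\notin\{0,1\}$, and let $\beta$ be either of these numbers. Then $1-\beta^{-1}\in Y$. The group contains $1-(1-\beta^{-1})^j$ for all $j\ge1$, so by induction it contains $\beta^{-j}$ for all $j\ge1$.

Since $\beta$ is an algebraic integer, it satisfies an equation $\beta^n+c_1\beta^{n-1}+\dots+c_n=0$ with $c_i\in\Z$. Dividing by $\beta^n$ shows that the group contains $1$. Dividing by $\beta^{n-1}$ then shows that it contains $\beta$. Finally, $\alpha=2+\beta_k-\beta_{k+1}$.
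\end{proof}

In particular, distinct embeddings of $F$ have distinct restrictions to $Y$.

\begin{lemma}\label{conelem}
The convex cone generated by $\{1-y:y\in Y\}$ is all of $F\otimes_\Q\R$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a nonzero real linear functional $\ell$ with $\ell(y)\le\ell(1)$ for all $y\in Y$. On $F$ we can write $\ell=\sum_\sigma c_\sigma\sigma$, where $\sigma$ ranges over the embeddings $F\to\C$ and $c_{\bar\sigma}=\overline{c_\sigma}$. For $z\in Y$ put
$$M(z)=\max\{|\sigma(z)|:c_\sigma\ne0\},\qquad T(z)=\{\sigma: c_\sigma\neq0,\ |\sigma(z)|=M(z)\}.$$
By \eqref{placeeq}, there is $z\in Y$ with $M(z)>1$. Choose such a $z$ for which $T:=T(z)$ has the fewest elements.

We claim that for each $y\in Y$, the modulus $|\sigma(y)|$ is the same for all $\sigma\in T$. Indeed, for large $j$ we have $M(z^jy)>1$, and $T(z^jy)$ consists of those $\sigma\in T$ that maximize $|\sigma(y)|$. The claim follows from the minimality of $T$.

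Let $j\to\infty$ along a sequence for which $(\sigma(z)/M(z))^j\to1$ for all $\sigma\in T$. Divide the inequality $\ell(z^jy)\le\ell(1)$ by $M(z)^j$ and pass to the limit. This gives $\sum_{\sigma\in T}c_\sigma\sigma(y)\le0$. By the claim,
\begin{equation}\label{negeq}
\sum_{\sigma\in T}c_\sigma\frac{\sigma(y)}{|\sigma(y)|}\le0\qquad\text{for all }y\in Y.
\end{equation}

Let $\Gamma\subseteq\mathbb T^T$ be the closure of the set of vectors $(\sigma(y)/|\sigma(y)|)_{\sigma\in T}$ with $y\in Y$. It is a compact group, and its coordinate functions $\gamma_\sigma$ are characters. They are nontrivial by \eqref{placeeq}. They are distinct, because the embeddings in $T$ are distinct on $Y$ and have equal moduli there. By \eqref{negeq}, the continuous function $\sum_{\sigma\in T}c_\sigma\gamma_\sigma$ is real and nonpositive on $\Gamma$. Its Haar integral is $0$, so it vanishes identically. This contradicts the linear independence of distinct characters.
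\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainth}]
Each of (c) and (d) implies (b). Since $\chi_L$ is a monic integer polynomial, (b) implies (a) by Theorem~\ref{EHJth}.

Assume (a). If $\alpha\in\Z$, then $\alpha\ge1$. The complete graph on $\alpha+1$ vertices gives (c), and it gives (d) by Lemma~\ref{dowlem} with $m=\alpha$.

Now let $\alpha\notin\Z$. By Lemmas~\ref{latlem} and~\ref{conelem}, there is a finite family of odd gadgets $H$, regular at $\alpha$, such that the numbers $p_H(\alpha)$ generate $F\otimes\R$ as a cone and generate a group containing $1$ and $\alpha$. Let $\mathcal M$ be the additive monoid that these numbers generate.

Every element of $F$ is a nonnegative real combination of the generators. Since the generators lie in $F$, it is also a nonnegative rational combination of them. So for each $p\in\mathcal M$ there is an integer $j\ge1$ with $-jp\in\mathcal M$. Then $-p=(j-1)p+(-jp)\in\mathcal M$. Thus $\mathcal M$ is a group, and it contains $1$ and $\alpha$.

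Let $k$ be the largest level in the family. Since $\alpha-k\in\mathcal M$, there are members $H_1,\dots,H_N$ of the family, repetitions allowed, with
$$k-\alpha+\sum_{i=1}^Np_{H_i}(\alpha)=0.$$
Let $G=G_k(H_1,\dots,H_N)$. By \eqref{hubeq}, $\ch_G(\alpha)=0$. As $\alpha\notin\Z$, this gives (c), and Lemma~\ref{dowlem} gives (d).
\end{proof}

Theorem~\ref{mainth} yields \eqref{rootseq}. The two conjectures of \cite{CM} follow by looking at the real conjugates.

\begin{corollary}
Let $\alpha$ be an algebraic integer.
\begin{enumerate}
\item[(1)] The number $\alpha+n$ is a chromatic root for all sufficiently large integers $n$. If $\alpha$ has no real conjugate, this holds for all $n\in\Z$.
\item[(2)] If $\alpha$ is a chromatic root, then so is $n\alpha$ for every integer $n\ge1$.
\end{enumerate}
\end{corollary}

Characteristic polynomials of bond lattices multiply under disjoint union of graphs. So we can treat the irreducible factors of a polynomial one at a time.

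\begin{corollary}\label{divcor}
A monic polynomial $f\in\Z[t]$ divides the characteristic polynomial of some bond lattice if and only if $f$ has no zero in $J$. In particular, the characteristic polynomial of every hyperplane arrangement divides that of a bond lattice.
\end{corollary}

\begin{remark}
Condition (d) cannot be restricted to the type A arrangements $\mathcal H_{2n-1}$. By the linear isomorphism of \cite{LW2}, a subarrangement of $\mathcal H_{2n-1}$ has the intersection lattice $\Pi_G$ of a bipartite graph $G$, and then $\chi_{\Pi_G}(2)=1$. Hence $\alpha-2$ is an algebraic unit for each of its zeros $\alpha$. This excludes the zero $\sqrt{-1}$ of Example~\ref{iex}. We do not know which numbers occur in type A.
\end{remark}

\section{Characteristic polynomials up to linear factors}\label{splitsec}

The graphs of the previous section give polynomials with many factors besides the one we asked for. In this section we show that, under a slightly stronger hypothesis, all the additional factors can be made linear.

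\begin{theorem}\label{splitth}
Let $f\in\Z[t]$ be monic with no zero in $(-\infty,1)\cup(1,3/2]$. Then there are a connected graph $G$ and integers $m_k\ge0$, almost all zero, such that
$$\chi_{\Pi_G}(t)=f(t)\prod_{k\ge1}(t-k)^{m_k}.$$
\end{theorem}

\subsection{The cone of split gadgets}

Call a gadget $H$ {\em split} if $d_H$ is a product of factors $t-k$ with integers $k\ge2$. The gadgets $B_k$ are split, and so are parallel compositions of split gadgets.

Let $R$ be the $\Q$-algebra of functions in $\Q(t)$ that are finite at $\infty$ and have all their poles in $\{2,3,\dots\}$. It is spanned by $1$ and the powers of the functions $\lambda_k$ of \eqref{Beq}. Let $R_0$ be the ideal of functions that vanish at $\infty$. Let $\mathcal C\subseteq R_0$ be the set of nonnegative rational combinations of the functions $p_H$ with $H$ split. For $b\ge3$ put
$$\theta_b:=(b-2)\lambda_b=\frac{b-2}{b-t}\in\mathcal C.$$
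These functions tend pointwise to $1$ as $b\to\infty$. We will produce split gadgets from Lemma~\ref{hublem} and the identity
\begin{equation}\label{uniteq}
\frac{(a-t)(a'-t)}{b-t}=(a+a'-b)-t+(a-b)(a'-b)\lambda_b.
\end{equation}

\begin{lemma}\label{monolem}
If $a'\ge a\ge3$ are integers, then $\theta_{a'}-\theta_a\in\mathcal C$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{hublem} with $k=a+a'-4$. Take $H_1$ and $H_2$ to be edges, and take the other gadgets to be $(a-2)(a'-2)$ copies of $B_2$. By \eqref{uniteq} with $b=2$, we have $\Phi=(a-t)(a'-t)/(2-t)$. So \eqref{sereq} gives a split gadget $H$ with $p_H=(2-t)\lambda_a\lambda_{a'}$. Finally, $\theta_{a'}-\theta_a=(a'-a)p_H$.
\end{proof}

Let $\mathcal C^+\subseteq R$ be the rational cone generated by $\mathcal C$ and the functions $1-\theta_b$, $b\ge3$. It contains $1=\theta_3+(1-\theta_3)$. By Lemma~\ref{monolem},
\begin{equation}\label{backeq}
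g\in\mathcal C^+\quad\Longrightarrow\quad g-g(\infty)(1-\theta_b)\in\mathcal C\ \text{ for all large }b.
\end{equation}
For $g\in R$ define
$$\|g\|:=\inf\{c\in\Q_{\ge0}: c+g\in\mathcal C^+\text{ and }c-g\in\mathcal C^+\}.$$
This is subadditive and absolutely homogeneous over $\Q$. Moreover $\|1\|\le1$ and $\|\theta_b\|\le1$.

\begin{lemma}\label{normlem}
For all $g\in R$ we have $\|g\|<\infty$. For all $g\in R_0$ we have $\|g\theta_b-g\|\to0$ as $b\to\infty$.
\end{lemma}

\begin{proof}
We already know that $\|\lambda_k\|<\infty$ for $k\ge3$. We show by induction on $j\ge1$ that $\|(t-k)^{-j}\|<\infty$ for all $k\ge2$. By parallel composition, $\mathcal C$ contains
$$1-u_k^j=-(t-k)^{-j}+g_1\qquad\text{and}\qquad 1-u_k^{j+1}u_{k+1}=(t-k)^{-j}+g_2.$$
Here $g_1$ and $g_2$ are linear combinations of $\lambda_{k+1}$ and the functions $(t-k)^{-i}$ with $1\le i<j$. So $c-g_1$ and $c-g_2$ lie in $\mathcal C^+$ for large $c$. Adding gives $c\pm(t-k)^{-j}\in\mathcal C^+$. This proves the first assertion.

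Now let $g\in R$ have denominator $D$. For large $b$ write
\begin{equation}\label{cuteq}
g\theta_b=g_b+g(b)\theta_b,\qquad g_b:=(g-g(b))\,\theta_b.
\end{equation}
The function $g_b$ has no pole at $b$. It therefore lies in the finite dimensional space of proper fractions with denominator $D$. As $b\to\infty$ it tends to $g-g(\infty)$ pointwise, hence in coordinates, hence with respect to $\|\cdot\|$. If $g\in R_0$, then also $\|g(b)\theta_b\|\le|g(b)|\to0$.
\end{proof}

Let
$$S:=\{g\in R: g+\delta\in\mathcal C^+\text{ for all rational }\delta>0\}.$$
This cone contains $\mathcal C^+$ and is closed under limits with respect to $\|\cdot\|$.

\begin{lemma}\label{prodlem}
The cone $S$ is closed under multiplication.
\end{lemma}

\begin{proof}
First let $H_1,H_2$ be split gadgets, and write $p_i=p_{H_i}$. We show that $p_1p_2\in S$. By Lemma~\ref{normlem} and \eqref{backeq}, there is a rational $c>0$ such that $c\theta_b-p_1-p_2\in\mathcal C$ for all large $b$. Fix such a $b$. Clearing denominators gives
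$$M\lambda_b=p_1+p_2+\sum_{i=3}^Np_{H_i},$$
where $M$ is a positive integer and the $H_i$ are split.

Let $a,a'>b$ be integers so large that $(a-b)(a'-b)\ge M$ and that $k:=a+a'-b$ exceeds the levels of $H_1,\dots,H_N$ and $B_b$. Append $(a-b)(a'-b)-M$ copies of $B_b$ to the list of gadgets. By \eqref{uniteq}, the function $\Phi$ of Lemma~\ref{hublem} is $(a-t)(a'-t)/(b-t)$. So \eqref{sereq} gives a split gadget, and
$$p_1p_2\,(b-t)\,\theta_a\theta_{a'}\in\mathcal C.$$
Note that $p_1p_2(b-t)\in R_0$. Let $a'\to\infty$ and then $a\to\infty$. Lemma~\ref{normlem} gives $p_1p_2(b-t)\in S$. Now divide by $b$ and let $b\to\infty$. Since $\|tp_1p_2\|<\infty$, we get $p_1p_2\in S$. Thus $\mathcal C\cdot\mathcal C\subseteq S$.

Next let $p\in\mathcal C$ and $b\ge3$. By Lemma~\ref{monolem}, $p(\theta_a-\theta_b)\in S$ for $a\ge b$. Letting $a\to\infty$ gives $p(1-\theta_b)\in S$. In particular, for $a\ge b'\ge3$ the cone $S$ contains
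$$(\theta_a-\theta_{b'})(1-\theta_b)+(1-\theta_a)=1-\theta_{b'}-\theta_a\theta_b+\theta_{b'}\theta_b.$$
Letting $a\to\infty$ gives $(1-\theta_{b'})(1-\theta_b)\in S$. Thus $\mathcal C^+\cdot\mathcal C^+\subseteq S$.

Finally, if $g,h\in S$, then $(g+\delta)(h+\delta)\in S$ for all rational $\delta>0$. Letting $\delta\to0$ gives $gh\in S$.
\end{proof}

\begin{lemma}\label{poslem}
If $g\in R$ is strictly positive on $(-\infty,3/2]$ and at $\infty$, then $g-\delta\in\mathcal C^+$ for some rational $\delta>0$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{normlem} and~\ref{prodlem}, Theorem~\ref{Krith} applies to $S$. Let $\varphi:R\to\R$ be a unital homomorphism that is nonnegative on $S$. Since $1-u_2^2=\lambda_2(2-\lambda_2)$ lies in $\mathcal C$, we have $0\le\varphi(\lambda_2)\le2$. So $\varphi(\lambda_2)=\lambda_2(a)$ for some $a\in(-\infty,3/2]\cup\{\infty\}$. The relations $\lambda_k(1+(k-2)\lambda_2)=\lambda_2$ show that $\varphi$ is evaluation at $a$.

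The set $(-\infty,3/2]\cup\{\infty\}$ is compact in the real projective line. Hence $g>2\delta$ on it for some rational $\delta>0$. By Theorem~\ref{Krith}, $g-2\delta\in S$, and so $g-\delta\in\mathcal C^+$.
\end{proof}

\subsection{From the cone to a graph}

It remains to pass from rational combinations of gadgets to integer combinations, and to supply the term $k-t$ of Lemma~\ref{hublem}. A factor $(a-t)^2$ with $a$ large does both.

\begin{proof}[Proof of Theorem~\ref{splitth}]
Attaching a pendant edge multiplies $\chi_{\Pi_G}$ by $t-1$. So we may assume that $f$ has degree $n\ge1$ and no zero in $(-\infty,3/2]$. Then $g:=f/(t-2)^n$ lies in $R$, satisfies $g(\infty)=1$, and is positive on $(-\infty,3/2]$. Choose $\delta$ as in Lemma~\ref{poslem}.

{\em Step 1: an interior point.} By Lemma~\ref{normlem}, there is a rational $\eta>0$ with $\delta/2\pm\eta\lambda_2^i\in\mathcal C^+$ for $1\le i\le n$. Then $g-\delta/2\pm\eta\lambda_2^i\in\mathcal C^+$. By \eqref{backeq}, for all large $b$,
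$$g-1\pm\eta\lambda_2^i+(1-\delta/2)\theta_b\in\mathcal C\qquad(1\le i\le n).$$
Take convex combinations and add multiples of $\theta_b$. We find that $\mathcal C$ contains
$$g-1+\sum_{i=1}^nc_i\lambda_2^i+c_0\theta_b$$
whenever the $c_i$ are rational, $\sum_{i\ge1}|c_i|\le\eta$ and $c_0\ge1-\delta/2$.

Let $\mathcal E$ be the space of proper fractions with denominator $(t-2)^n(t-b)$. It has the basis $\lambda_2,\dots,\lambda_2^n,\theta_b$. In \eqref{cuteq} we have $g_b\to g-1$ and $g(b)\to1$. Hence for large $b$, the function $g\theta_b$ is an interior point of $\mathcal C\cap\mathcal E$ in $\mathcal E$. Fix such a $b$. Then
$$h:=g\lambda_b=-\frac{f(t)}{(t-2)^n(t-b)}$$
is also an interior point.

{\em Step 2: the lattice.} Let $\Lambda\subseteq\mathcal E$ be the group of fractions with integer numerator over $(t-2)^n(t-b)$. It is generated by $\lambda_2,\dots,\lambda_2^n$ and $\lambda_2^n\lambda_b$. For $0\le i\le n$ and $0\le j\le1$, put
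$$\pi_{ij}:=1-u_2^iu_b^j\in\mathcal E.$$
Each $\pi_{ij}$ is $p_H$ for a split gadget with $d_H=(t-2)^i(t-b)^j$. For $(i,j)\ne(0,0)$, the coefficients in the expansion of $\lambda_2^i\lambda_b^j=(1-u_2)^i(1-u_b)^j$ sum to zero. So every element of $\Lambda$ is an integer combination of the $\pi_{ij}$.

By Step 1, $h-\varepsilon\sum\pi_{ij}\in\mathcal C$ for some rational $\varepsilon>0$. Clearing denominators gives
\begin{equation}\label{inteq}
Mh=\sum_{i,j}\pi_{ij}+h',
\end{equation}
where $M$ is a positive integer and $h'$ is a finite sum of functions $p_H$ with $H$ split. Let $\mathcal F$ be the finite family of gadgets that occur on the right of \eqref{inteq}.

{\em Step 3: the graph.} Division with remainder gives $th=-1+h_1$ and $t^2h=-t+c+h_2$, with $c\in\Z$ and $h_1,h_2\in\Lambda$. For an integer $a$ we therefore have
$$(a-t)^2h=(2a+c)-t+(a^2h-2ah_1+h_2).$$
Let $a$ be a large multiple of $M$. By \eqref{inteq}, $a^2h=(a^2/M)(\sum\pi_{ij}+h')$. By Step 2, $-2ah_1+h_2$ is an integer combination of the $\pi_{ij}$ with coefficients $O(a)$. Hence
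$$a^2h-2ah_1+h_2=\sum_{i=1}^Np_{H_i},$$
where $H_1,\dots,H_N\in\mathcal F$ and the gadget of $\pi_{n1}$ occurs at least once. Moreover $k:=2a+c$ exceeds every level in $\mathcal F$.

Let $G=G_k(H_1,\dots,H_N)$. Then $\Phi=(a-t)^2h$, and \eqref{hubeq} gives
$$\ch_G(t)=f(t)\,(t)_{k+N}\,(t-a)^2\,\frac{\prod_{i}d_{H_i}(t)}{(t-2)^n(t-b)}.$$
The last fraction is a polynomial whose zeros are integers greater than $1$. Since $t$ divides $\ch_G$ only once, $G$ is connected. Dividing by $t$ completes the proof.
\end{proof}

Any monic integer polynomial satisfies the hypothesis of Theorem~\ref{splitth} after a large enough shift. We obtain a strong form of the $\alpha+n$ conjecture. It also reduces the inverse Galois problem for chromatic polynomials, considered in \cite{CM}, to the classical one.

\begin{corollary}
Let $f\in\Z[t]$ be monic. For every sufficiently large integer $n$, there is a graph whose chromatic polynomial is $f(t-n)$ times a product of linear factors with integer zeros. Consequently, every finite Galois extension of $\Q$ is the splitting field of a chromatic polynomial.
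\end{corollary}

By Theorem~\ref{EHJth}, the constant $3/2$ in Theorem~\ref{splitth} cannot be replaced by any number smaller than $32/27$. We do not know whether it can be replaced by $32/27$, as it can in Corollary~\ref{divcor}.

\begin{thebibliography}{99}

\bibitem{Bohn1} A.~Bohn, \emph{Chromatic polynomials of complements of bipartite graphs}, Graphs Combin. \textbf{30} (2014), 287--301.

\bibitem{Bohn2} A.~Bohn, \emph{A dense set of chromatic roots which is closed under multiplication by positive integers}, Discrete Math. \textbf{321} (2014), 45--52.

\bibitem{CM} P.~J. Cameron and K.~Morgan, \emph{Algebraic properties of chromatic roots}, Electron. J. Combin. \textbf{24} (2017), no.~1, Paper 1.21.

\bibitem{EHJ} H.~Edwards, R.~Hierons, and B.~Jackson, \emph{The zero-free intervals for characteristic polynomials of matroids}, Combin. Probab. Comput. \textbf{7} (1998), 153--165.

\bibitem{GJ} L.~A. Goldberg and M.~Jerrum, \emph{The complexity of computing the sign of the Tutte polynomial}, SIAM J. Comput. \textbf{43} (2014), 1921--1952.

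\bibitem{HR} D.~J. Harvey and G.~F. Royle, \emph{Chromatic roots at 2 and the Beraha number $B_{10}$}, J. Graph Theory \textbf{95} (2020), 445--456.

\bibitem{Het} G.~Hetyei, \emph{Alternation acyclic tournaments}, European J. Combin. \textbf{81} (2019), 1--21.

\bibitem{Jac} B.~Jackson, \emph{A zero-free interval for chromatic polynomials of graphs}, Combin. Probab. Comput. \textbf{2} (1993), 325--336.

\bibitem{JS} B.~Jackson and A.~D. Sokal, \emph{Zero-free regions for multivariate Tutte polynomials (alias Potts-model partition functions) of graphs and matroids}, J. Combin. Theory Ser. B \textbf{99} (2009), 869--903.

\bibitem{Kri} J.-L. Krivine, \emph{Anneaux pr\'eordonn\'es}, J. Analyse Math. \textbf{12} (1964), 307--326.

\bibitem{LW1} A.~Lazar and M.~L. Wachs, \emph{On the homogenized Linial arrangement: intersection lattice and Genocchi numbers}, Proceedings of FPSAC 2019, arXiv:1811.06882.

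\bibitem{LW2} A.~Lazar and M.~L. Wachs, \emph{The homogenized Linial arrangement and Genocchi numbers}, Comb. Theory \textbf{2} (2022), no.~1, arXiv:1910.07651.

\bibitem{Mar} M.~Marshall, \emph{Positive polynomials and sums of squares}, Mathematical Surveys and Monographs, vol.~146, American Mathematical Society, 2008.

\bibitem{PS} A.~Postnikov and R.~P. Stanley, \emph{Deformations of Coxeter hyperplane arrangements}, J. Combin. Theory Ser. A \textbf{91} (2000), 544--597.

\bibitem{Read} R.~C. Read, \emph{An introduction to chromatic polynomials}, J. Combinatorial Theory \textbf{4} (1968), 52--71.

\bibitem{Sok} A.~D. Sokal, \emph{Chromatic roots are dense in the whole complex plane}, Combin. Probab. Comput. \textbf{13} (2004), 221--261.

\bibitem{Sta} R.~P. Stanley, \emph{An introduction to hyperplane arrangements}, Geometric combinatorics, IAS/Park City Math. Ser., vol.~13, American Mathematical Society, 2007, pp.~389--496.

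\bibitem{Tho} C.~Thomassen, \emph{The zero-free intervals for chromatic polynomials of graphs}, Combin. Probab. Comput. \textbf{6} (1997), 497--506.

\bibitem{Wilf} H.~S. Wilf, \emph{Which polynomials are chromatic?}, Colloquio Internazionale sulle Teorie Combinatorie (Roma, 1973), Tomo I, Accad. Naz. Lincei, Rome, 1976, pp.~247--256.

\bibitem{Zas} T.~Zaslavsky, \emph{Facing up to arrangements: face-count formulas for partitions of space by hyperplanes}, Mem. Amer. Math. Soc. \textbf{1} (1975), no.~154.

\end{thebibliography}

\end{document}
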